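\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}
\def\R{\mathbb R}\def\T{\mathbf T}\def\Ric{\mathrm{Ric}}\def\Rm{\mathrm{Rm}}
\def\Wc{\mathcal W}\def\Sc{\mathcal S}\def\Lc{\mathcal L}\def\Ec{\mathcal E}
\def\hs{\hat\sigma}\def\eps{\varepsilon}

\begin{document}
\title{Complete Ricci flows can merge in finite time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a theorem of Kotschwar, a complete Ricci flow of bounded curvature is determined by its final metric, and so cannot acquire new isometries. We show that completeness alone implies neither conclusion. In every dimension $n\ge3$ we construct two distinct smooth complete Ricci flows, with polynomial curvature growth, which agree at the final time. We first use matched asymptotics to build a flow in which fast cigar solitons swallow large regions. Carleman estimates then show that small perturbations of this flow can be steered exactly to zero from their initial data.

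\medskip\noindent{\bf Keywords:} Ricci flow, backward uniqueness, null controllability, Carleman estimates, matched asymptotics.
\end{abstract}

\section{Introduction}

This paper asks how much of its past a solution of Hamilton's Ricci flow $\partial_tg=-2\Ric(g)$ remembers. Our flows are smooth up to both ends of their time interval, and are called complete when every time slice is complete. Kotschwar \cite{K1} proved that two complete flows \emph{of bounded curvature} which agree at time $T$ agree at all earlier times. He deduced that the isometry group of such a flow cannot grow, answering a question of Fischer. For general complete flows, the two questions have to our knowledge remained open:
\begin{enumerate}
\item[Q1:] is a complete Ricci flow on $[0,T]$ determined by $g(T)$?
\item[Q2:] is every isometry of $g(T)$ an isometry of $g(0)$?
\end{enumerate}
In every dimension $n\ge3$ our answers are:
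\begin{enumerate}
\item[A1:] no, even if the curvature grows at most polynomially;
\item[A2:] no, a reflection symmetry can appear at time $T$.
\end{enumerate}

For the forward problem, the curvature bound of Chen and Zhu \cite{CZ} has often proved dispensable. Topping \cite{To} removed it on surfaces, and Chen \cite{C} did so for a class of three-dimensional initial metrics. Recently Huang and Peng \cite{HP} obtained short-time uniqueness among all complete flows when the initial Ricci curvature and injectivity radius are bounded below. Backward in time, Kotschwar and Wang \cite{KW} proved uniqueness for self-similar flows ending on a cone without even assuming completeness.

For the heat equation on $\R^n$, backward uniqueness fails by the examples of Tychonoff and Jones \cite{J}. These solutions grow faster than every Gaussian, so they cannot serve as perturbations of a metric. We need a Ricci flow along which \emph{small, rapidly decaying} perturbations can vanish at the final time.

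Our flow is invariant under a circle action. Its orbit space is a planar domain whose boundary, the \emph{front}, consists of tips of thin cigar solitons and moves inwards. The domain is a narrow strip along the $x$-axis, with very large reservoirs attached along $|x|>X$, where $X\to\infty$ at the final time. A perturbation stored in a reservoir acts as a control on the strip, and the reservoir is then swallowed by the front. This leads to the main result.

\begin{Theorem}\label{main}
Let $n\ge3$. There are $T>0$ and smooth complete Ricci flows $g_1,g_2$ on $(S^2\times\R^{n-2})\times[0,T]$ such that
\begin{enumerate}
\item[$(i)$] $g_1(T)=g_2(T)$, and $g_1(t)\ne g_2(t)$ for every $t<T$;
\item[$(ii)$] some involution is an isometry of $g_2(T)$ but not of $g_2(0)$;
\item[$(iii)$] $|\Rm(g_i(t))|\le C(1+d_{g_i(t)}(o,\cdot))^{20}$ for a fixed point $o$, $i=1,2$ and all $t$.
\end{enumerate}
\end{Theorem}

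\begin{Remark}
The exponent $20$ has not been optimised. We make no claim about surfaces or about K\"ahler--Ricci flows.
\end{Remark}

Several of our tools come from earlier work. Long thin cigars were used to produce unbounded curvature by Giesen and Topping \cite{GT}, and our expansion follows the boundary layer method of Vishik and Lyusternik \cite{VL}. Stability of the front rests on an inequality of Anderson and Chow \cite{AC}. The duality argument and the exponential convexification of weights follow Fursikov and Imanuvilov \cite{FI}. The weight used in the reservoirs adapts one of Escauriaza, Seregin and \v Sver\'ak \cite{ESS}.

\section{A control problem}

Let $g$ be a Ricci flow, let $P=\partial_t-\Delta_L$ be its Lichnerowicz heat operator, and let $P^*$ be the formal adjoint in $L^2(dV_g\,dt)$. The metric $g+h$ solves the Ricci--DeTurck flow \cite{D} with background $g$ exactly when
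\begin{equation}\label{deturck}
Ph=Q(h),\qquad Q(h)=h*\nabla^2h+\nabla h*\nabla h+\Rm*h*h,
\end{equation}
where the contractions have coefficients smooth in $h$. Pulling back by the flow of a vector field of size $O(|\nabla h|)$ turns $g+h$ into a Ricci flow. We want to solve \eqref{deturck} with $h=0$ at the final time and with free initial data.

Put $M=S^2\times\R$. \emph{Invariant} will mean invariant under $O(2)$ acting on $S^2$. For $t\in[0,1)$, $x\in\R$ and a large constant $L_0$, set
\[
\sigma=1-t,\quad \delta=10^{-3},\quad X=\sigma^{-1/\delta},\quad L=(L_0^2+x^2)^{1/2},\quad \bar L=\max\{L,X\}.
\]

\begin{Proposition}\label{key}
There are a complete invariant Ricci flow $g$ on $M\times[0,1]$, an involution $\iota$ preserving every $g(t)$, and a smooth proper invariant function $x$ on $M\times[0,1]$ with $x\circ\iota=-x$, such that:
\begin{enumerate}
\item[$(i)$] $|\nabla x|\le C$, $|\partial_tx|\le CL$, and $g$ has bounded geometry at scale $L^{-10}$;
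\item[$(ii)$] there are $\sigma_1>0$ and a function $\Wc(x,\sigma)\le-\bar L$, with local Lipschitz constant at most $C\bar L^3$, for which
\begin{equation}\label{obs}
\|e^{1.1\Wc}\psi\|_{L^2}\le C\|e^{0.9\Wc}P^*\psi\|_{L^2}
\end{equation}
for all smooth invariant symmetric $2$-tensors $\psi$ with compact support in $\{0<\sigma<\sigma_1\}$.
\end{enumerate}
\end{Proposition}

This is proved in Sections \ref{sec:front} and \ref{sec:carleman}. Let $t_0=1-\sigma_1/2$, and use parabolic H\"older norms on cylinders of radius $r=c\bar L^{-20}$. The oscillation of $\Wc$ on such a cylinder is bounded. Define Banach spaces of invariant tensors on $M\times[t_0,1)$ by
\[
\|h\|_{\mathcal X}=\sup e^{-0.8\Wc}|h|_{C^{2,1/2}},\qquad \|F\|_{\mathcal Y}=\sup e^{-1.5\Wc}|F|_{C^{0,1/2}} .
\]
Since $e^{0.1\Wc}$ absorbs every power of $\bar L$, small $h,h'$ satisfy
\begin{equation}\label{quad}
\|Q(h)-Q(h')\|_{\mathcal Y}\le C(\|h\|_{\mathcal X}+\|h'\|_{\mathcal X})\|h-h'\|_{\mathcal X}.
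\end{equation}

\begin{Lemma}
There is a bounded linear map $G:\mathcal Y\to\mathcal X$ with $PGF=F$.
\end{Lemma}
\begin{proof}
Extend $F$ by reflection across $t_0$, and cut it off within time $r^2$. Then $\|e^{-1.1\Wc}F\|_{L^2}\le C\|F\|_{\mathcal Y}$. By \eqref{obs}, the functional $e^{0.9\Wc}P^*\psi\mapsto\langle F,\psi\rangle$ is well defined and bounded. Write its Riesz representative, in the closure of its domain, as $e^{-0.9\Wc}h$. Averaging test tensors over $O(2)$ shows that $Ph=F$ in distributions. Interior parabolic estimates give $|h|_{C^{2,1/2}}\le C\bar L^Ce^{0.9\Wc}\|F\|_{\mathcal Y}$. Set $GF=h$.
\end{proof}

\section{Proof of the main result}

Taking products with $\R^{n-3}$, we may assume $n=3$. Choose $z_0$ with $x_0:=x(z_0,t_0)\ne0$ and $\nabla x(z_0,t_0)\ne0$. Let $\zeta$ be an invariant cut-off, equal to $1$ near $(z_0,t_0)$ and supported close to its orbit. For large $\nu$ and $t\ge t_0$, put
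\[
h_\nu=\nu^{-2}\zeta\,e^{-\nu^2|\nabla x|^2(t-t_0)}\cos(\nu(x-x_0))\,g,\qquad h_*=h_\nu-GPh_\nu .
\]
The leading terms of $Ph_\nu$ cancel, so $\|Ph_\nu\|_{\mathcal Y}=O(\nu^{-1/2})$. Thus $Ph_*=0$, and $h_*,\nabla h_*\to0$ uniformly as $\nu\to\infty$. The linearised scalar curvature satisfies $R'(fg)=-2\Delta f-Rf$. Hence, at time $t_0$,
\begin{equation}\label{scal}
R'(h_*)(z_0)\to2|\nabla x|^2(z_0)>0,\qquad R'(h_*)(\iota z_0)\to0 .
\end{equation}

Fix a large $\nu$. For small $\eps>0$, \eqref{quad} and the contraction principle give a solution of $h=\eps h_*+GQ(h)$ with $\|h-\eps h_*\|_{\mathcal X}=O(\eps^2)$. It solves \eqref{deturck}. By parabolic regularity it is smooth on $M\times(t_0,1]$, and $h(1)=0$. The DeTurck field is bounded, so by Proposition \ref{key}$(i)$ it generates diffeomorphisms $\varphi_t$, which we normalise by $\varphi_1=\mathrm{id}$. Then $g_1=g$ and $g_2=\varphi_t^*(g+h)$ are complete Ricci flows which agree at $t=1$. Their curvature is $O(L^{20})$, which gives $(iii)$.

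The map $\varphi_{t_0}$ moves $z_0$ and $\iota z_0$ by at most $C\eps\sup|\nabla h_*|+O(\eps^2)$. If $\nu$ is large and then $\eps$ is small, \eqref{scal} therefore implies $R_{g_2}(z_0,t_0)>R_{g_2}(\iota z_0,t_0)$. This persists at some $t_1>t_0$. So $\iota$ is not an isometry of $g_2(t_1)$, and in particular $g_2(t_1)\ne g_1(t_1)$. Restrict both flows to the interval between $t_1$ and the first later time at which they agree. \qed

\section{Asymptotics near the front}\label{sec:front}

Here we construct $g$. Constants in this section do not depend on $L_0$.

\subsection{Outer region}

On the $(x,y)$-plane, put
\[
\ell=L^{9/10},\quad K=L^{4/5},\quad V=L^{10},\quad \tau=L^{-\delta},\quad\lambda=L^{13/20},\quad s=|y|-\ell,\quad \varsigma=sL^{-2/3}.
\]
Let $\beta$ be smooth and non-decreasing, with $\beta=0$ on $(-\infty,1]$ and $\beta=1$ on $[2,\infty)$. Define
\[
g_B=\chi^2dx^2+dy^2,\qquad\chi=(L^{100}s)^{\beta(\varsigma)},\qquad v_0=K(V/K)^{\beta(\varsigma-1)},
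\]
with $\chi=1$ for $\varsigma\le1$. The front will pass a point at the time $\sigma=S$, where $\partial_sS=1/v_0$ and
\begin{equation}\label{S}
S=\tau+s/V\quad(\varsigma\ge3),\qquad S=\tau_1(x)+s/K\quad(\varsigma\le2).
\end{equation}
The first formula fixes the constant of integration. The second defines $\tau_1$, and $\partial_x^j(\tau_1-\tau)=O(L^{-2/15-j})$. The speed of the front is $v=1/|\nabla_BS|$. We use this definition for $|y|\ge\ell/2$, and interpolate with $\beta(4|y|/\ell)$ to $v=K$ for $|y|\le\ell/4$. The outer metric is $\bar g=g_B+4v^{-2}d\theta^2$, $\theta\in\R/2\pi\mathbb Z$.

We work on $\{S\le2\}$, with $\sigma\in[-1,2]$. A field is \emph{slow of size $\eps$} if its derivatives $\nabla_B^j\partial_\sigma^k$ are $O(\eps\lambda^{-j})$ for all $j,k$. In the frame $(\chi^{-1}\partial_x,\partial_y)$, each derivative of $\log\chi$ or $\log v_0$ contributes a factor $O(L^{-2/3}\log L)$. Also $v_0\chi^{-1}\partial_xS$ is slow of size $L^{-1/10}$ for $y\ne0$. Hence $v$, $v\,dS$ and $\Rm(\bar g)$ are slow of sizes $v$, $1$ and $\lambda^{-2}$, and
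\begin{equation}\label{v}
v=v_0(1+O(L^{-1/5})),\qquad \lambda\le v\le CK\chi .
\end{equation}

\subsection{Inner region}

Hamilton's cigar $\mathsf C$ is the plane with polar coordinates $(\sqrt\rho,\theta)$ and metric $u^{-1}d\rho^2+4u\,d\theta^2$, where $u=1-e^{-\rho}$. It has $R=e^{-\rho}$ and $\nabla^2\rho=\Ric$. Let $\hat g$ be the product metric on $\mathsf C\times\R$, with orthonormal frame
\begin{equation}\label{frame0}
\big(\partial_1,\ \sqrt u\,\partial_\rho,\ \partial_\theta/(2\sqrt u)\big).
\end{equation}
A \emph{profile} is a smooth invariant tensor field on $\mathsf C\times\R$ which is constant along $\R$. It is \emph{decaying} if it is $O(e^{-c\rho})$, with all derivatives, for every $c<1$. It is \emph{convergent} if, in the frame \eqref{frame0}, it is $\beta(\rho)$ times a constant plus a decaying profile.

Write $\Lc$ for the Lie derivative and $BH=\operatorname{div}H-\frac12\nabla\operatorname{tr}H$. The linearisation of $\Lc_{\nabla\rho}\hat g-2\Ric$, when the metric varies by $H$ and the vector field by $Z$, is
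\begin{equation}\label{lin}
\mathsf L_0H+\Lc_{Z-BH}\,\hat g,\qquad \mathsf L_0=\Delta+\nabla_{\nabla\rho}+2\Rm .
\end{equation}

\begin{Lemma}\label{inner}
There is a continuous linear map, commuting with the reflection of $\R$, which assigns to each decaying profile $F$ a convergent profile $H$ with $\mathsf L_0H=F$. Moreover $BH$ is decaying.
\end{Lemma}
\begin{proof}
On a small disc about the tip, the problem with zero Dirichlet data is uniquely solvable. Its solution is smooth and invariant. Continue it as a solution of the linear ordinary differential system in $\rho$. For $\rho\ge1$ this system has the form $H''+H'=F/u+O(e^{-\rho})(H,H')$. Gronwall's lemma shows that $H$ and $H'$ are bounded. Integrating $(e^\rho H')'$ then shows that $H'$ is decaying. The connection coefficients of \eqref{frame0} are $O(e^{-\rho})$, so $BH$ is decaying too.
\end{proof}

\subsection{Composite expansion}

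Our space-time is $\{S\le\sigma,\ 0\le\sigma\le2\}\times S^1$, with the circles over the front $\{S=\sigma\}$ collapsed to points. Near the front, $(x,\sigma,\sqrt{\sigma-S}\,e^{i\theta})$ are smooth coordinates. Each time slice is diffeomorphic to $M$. With $\mathbf n=-v\nabla_BS$, set
\[
\rho=v^2(\sigma-S),\qquad g_0=g_B+(u^{-1}-1)v^2dS^2+4uv^{-2}d\theta^2,\qquad \T_0=\partial_\sigma-ve^{-\rho}\mathbf n .
\]
Both $g_0$ and $\T_0$ are smooth across the front. Let $E_1$ be a unit tangent to the level curves of $S$. The $g_0$-orthonormal frame $(E_1,\sqrt u\,\mathbf n,v\partial_\theta/(2\sqrt u))$ is identified with \eqref{frame0}.

A \emph{two-scale field} of size $\eps$ is a family of convergent profiles, depending on $(x,y,\sigma)$, which is slow of size $\eps$ in every seminorm. Evaluating at $\rho=v^2(\sigma-S)$ turns it into a smooth field $H=\beta(\rho)\bar H+\tilde H$ on space-time, with \emph{outer part} $\bar H$ and \emph{decaying part} $\tilde H$. All decaying terms, including $e^{-\rho}$, are tacitly multiplied by $\beta(2S+3)$. This changes them only where $\rho\ge v^2/2$, hence by less than any power of $L$. On $\{S\le-1\}$ only outer parts remain, and no frame is needed.

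Direct differentiation gives
\[
E_1\rho=2\rho E_1\log v,\qquad \mathbf n\rho=v+2\rho\,\mathbf n\log v,\qquad \T_0\rho=v^2u-2\rho ve^{-\rho}\,\mathbf n\log v .
\]
The fields $\rho\partial_\rho$ and $d\rho$ are smooth on $\mathsf C$, and multiplication by $\rho$ preserves decay. The chain rule therefore gives the following.

\smallskip\noindent
{\bf Differentiation rule.} \emph{On two-scale fields, $v^{-1}\nabla$ and $v^{-2}\Lc_{\T_0}$ act as $\nabla$ and $\Lc_{\nabla\rho}$ act on profiles, up to two-scale errors smaller by the factor $(v\lambda)^{-1}\le\lambda^{-2}$. The outer part of a derivative is the corresponding derivative of the outer part, taken with $\bar g$ and $\partial_\sigma$.}
\smallskip

For a metric $g$ on the slices and a vector field $\T$ with $\T\sigma=1$, put $E=\Lc_\T g-2\Ric(g)$. When $E=0$, identifying the slices along $\T$ produces a Ricci flow with $\partial_t=-\T$.

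\begin{Lemma}\label{formal}
For every $N$ there are $g_N=g_0+H$ and $\T_N=\T_0+vZ$, symmetric under $x\mapsto-x$, whose error $E$ is two-scale of size $L^{-N}$. Here $H$ is two-scale and $Z$ is decaying. Both have size $\lambda^{-2}$ everywhere, and size $(Vs)^{-1}$ on $\{\varsigma>3\}$.
\end{Lemma}
\begin{proof}
Say that a pair has accuracy $\eps$ if $\bar E$ has size $\eps$ and $\tilde E$ has size $v^2\eps$. The cigar is a soliton, so $(g_0,\T_0)$ has accuracy $\lambda^{-2}$. On $\{\varsigma>3\}$ the base is flat, because $\chi$ is linear in $y$. There $\nabla\log v=O(L^{-100})$, and the level curves of $S$ have curvature $O(1/s)$. So the accuracy on this set is $(Vs)^{-1}$.

It suffices to improve an accuracy $\eps$ to $\lambda^{-2}\eps$ by corrections of size $\eps$ which are local in $(x,y)$. By the differentiation rule, adding $(H,vZ)$ of size $\eps$ changes $\bar E$ by $\partial_\sigma\bar H$, and changes $\tilde E$ by $v^2$ times \eqref{lin}, up to terms of accuracy $\lambda^{-2}\eps$.

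First add $-\beta(\rho)\int_0^\sigma\bar E$. Now $\bar E$ has size $\lambda^{-2}\eps$, while $\tilde E$ still has size $v^2\eps$. Next freeze the slow time variable in $\tilde E$ at $\sigma=S(x,y)$. Since $\sigma-S=\rho/v^2$, this changes $\tilde E$ by a decaying term of size $\eps\le v^2\lambda^{-2}\eps$. Solve $\mathsf L_0H=-v^{-2}\tilde E$ by Lemma \ref{inner}, multiply $H$ by $\beta(2S+3)$, and take $Z=BH$. This removes $\tilde E$ to the required accuracy. It does not spoil $\bar E$, because $\partial_\sigma\bar H=0$.
\end{proof}

We call $\{\rho\ge100\log L\}$ the \emph{bulk}. There all decaying terms, with four derivatives, are $O(L^{-50})$. Outside the bulk, a decaying term of size $\lambda^{-2}$ is $O(\eta e^{-\rho})$, where $\eta=L^{-1.29}$. In particular
$R=v^2e^{-\rho}(1+O(\eta))+O(\lambda^{-2})$.
For large $L_0$, this and \eqref{v} give
\begin{equation}\label{bounds}
\begin{gathered}
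U:=R+2\ge1,\qquad|\Rm|\le CU,\qquad|\nabla U|\le CvU,\\
|\nabla x|\le C,\qquad v|\nabla x|+|\nabla^2x|+|\T x|\le CK .
\end{gathered}
\end{equation}
Thus the slices are complete, and the flow of $\T$ identifies them with one another.

\subsection{The exact flow}

\begin{Lemma}\label{barrier}
Suppose that \eqref{bounds} holds and that $|E|+|\nabla^2E|\le C$. There is a function $\mathcal V$ such that $2\Rm(h,h)+C|E||h|^2\le\mathcal V|h|^2$ for all symmetric $h$, and such that
\[
(\partial_t-\Delta-\mathcal V)(Ue^\Psi)\ge Ue^\Psi
\]
wherever $\Psi(x,\sigma)$ satisfies $-\Psi_\sigma\ge C(1+\Psi_x^2+|\Psi_{xx}|+K|\Psi_x|)$.
\end{Lemma}
\begin{proof}
In dimension three, $R\,\Rm(h,h)\le|\Ric|^2|h|^2$ for every metric and every symmetric $h$ \cite[\S\S3--4]{AC}. As $|\Rm|\le CU$, we may take $\mathcal V=2|\Ric|^2/U+C$. We have $(\partial_t-\Delta)U\ge2|\Ric|^2-CU$. The terms containing $\Psi$ are bounded by \eqref{bounds}.
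\end{proof}

Take $N=2000$ and the pair $(g_{2N},\T_{2N})$. We solve $Ph=Q(h)+\beta(5-2\sigma)E$ with $h=0$ at $\sigma=2$. For $|F|\le L^{-N}$, solve $Ph=F$ by a symmetric Dirichlet exhaustion, using the barrier with $\Psi=-N\log L+C(2-\sigma)$. This gives $|h|\le CL^{20-N}$, together with Schauder estimates at scale $L^{-10}$. Since $E=O(L^{-2N})$, the contraction principle applies once $L_0$ is large.

Set $g=g_{2N}+h$, and absorb the DeTurck field into $\T_{2N}$ to obtain $\T$. For $\sigma\le1$ this is a smooth complete Ricci flow. It differs from $(g_{2N},\T_{2N})$ by $O(L^{-1000})$ in $C^{10}$, which is negligible in all that follows. With $\iota$ induced by $x\mapsto-x$, Proposition \ref{key}$(i)$ holds.

\section{Carleman estimates}\label{sec:carleman}

Now $L_0$ is fixed. Constants do not depend on $\sigma_1$ or $\psi$, and $o(1)$ refers to $\sigma_1\to0$. Put
\[
\ell_X=X^{9/10},\qquad a=(L-X)/\ell_X,\qquad\hs=\sigma-\tau .
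\]
On $\{a\le-1\}$ we have $\sigma<\tau_1$. By \eqref{S}, the orbit space there is the flat strip $|y|\le\ell-K(\tau_1-\sigma)$, whose edges we call the \emph{walls}. On $\{a\ge1\}$ the front lies far out, at $s=V\hs$. For $1\le a\le3$ we have $\hs\asymp L^{-0.101}$.

Write $\|\psi\|_{W,D}=\|e^W(|\psi|+|\nabla\psi|)\|_{L^2(D)}$. A weight $W$ is \emph{admissible} on $D$ if
\[
\|\psi\|_{W,D}\le C\|L^Ce^WP^*\psi\|_{L^2}
\]
for all invariant $\psi$ with compact support in $D\cap\{0<\sigma<\sigma_1\}$. We construct six admissible weights and then chain the estimates together.

\subsection{The commutator inequality}

Let $D_\sigma$ be the metric-compatible time derivative, so that $P^*=D_\sigma+R-\Delta-2\Rm$. Put $f=e^W\psi$ and
\[
q=\T W+|\nabla W|^2,\qquad\Sc=\Delta+q,\qquad\mathcal A=D_\sigma+R/2+2\nabla_{\nabla W}+\Delta W .
\]
Then $e^WP^*\psi=(\mathcal A-\Sc)f+\Rm*f$, with $\Sc$ symmetric and $\mathcal A$ skew. Integration by parts gives
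$-2\langle\mathcal Af,\Sc f\rangle=2\langle[\nabla,\mathcal A]f,\nabla f\rangle+\langle\dot qf,f\rangle$, where
\begin{equation}\label{qdot}
\dot q=(\T+2\nabla W)q=\T^2W+4\langle\nabla W,\nabla\T W\rangle+(4\nabla^2W-2\Ric)(\nabla W,\nabla W).
\end{equation}
Expand $\|(\mathcal A-\Sc)f\|^2$, and integrate $\langle\Sc f,mf\rangle$ by parts for an arbitrary function $m$. The result is
\begin{equation}\label{comm}
2\|e^WP^*\psi\|^2\ge\iint(4\nabla^2W-mg)(\nabla f,\nabla f)+(\dot q+mq)|f|^2-\mathcal R,
\end{equation}
where $\mathcal R$ is a sum of universal multiples of
\begin{gather*}
\Ric(\nabla f,\nabla f),\quad\langle\Rm(e_i,\nabla W)f,\nabla_if\rangle,\quad\langle[\nabla,D_\sigma]f,\nabla f\rangle,\quad\langle\nabla_{\nabla\Delta W}f,f\rangle,\\
(|\Rm|^2+m^2)|f|^2,\qquad|\nabla m||f||\nabla f| .
\end{gather*}
Here $[\nabla,D_\sigma]f=\nabla\Ric*f$.

Invariance enters through the following bound. If $e_\theta$ is the unit vector along the circles, then $|\nabla_{e_\theta}f|\le C|\nabla\log|\partial_\theta||\,|f|$. Hence
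\begin{equation}\label{theta}
|\nabla_{e_\theta}f|\le C(ve^{-\rho}+\lambda^{-1})|f|\qquad(\rho\ge1).
\end{equation}

\begin{Lemma}\label{crit}
Let $D$ lie in the bulk and in $\{L\ge X/2\}$. Let $\xi\ge c(L+|\nabla W|)$ and $c\le\omega\le C\xi$ be functions with $|m|+|\nabla m|\le C\omega$, $|\nabla^2W|\le C\xi$ and $|\nabla\Delta W|=o(\omega\xi)$. Suppose that
\[
4\nabla^2W\ge(m+\omega)g\ \text{ on }e_\theta^\perp,\qquad\dot q+mq\ge\omega\xi^2 .
\]
Then $W$ is admissible on $D$.
\end{Lemma}
\begin{proof}
On $D$ both $\Rm$ and $\nabla\Rm$ are $o(1)$. By \eqref{theta}, the integrand in \eqref{comm} is at least $(1-o(1))\,\omega(|\nabla f|^2+\xi^2|f|^2)$.
\end{proof}

\subsection{The strip}

Let $x_1$ and then $\Lambda$ be large constants. Choose a smooth $\Phi$ on $[-2,\infty)$ with $\Phi'>0$, such that $\Phi''/\Phi'\ge\Lambda$ for $x\le x_1+1$, and $\Phi''/\Phi'\ge\delta/x$ for $x\ge x_1$, with equality for $x\ge x_1+2$. Then $\Phi'\asymp L^\delta$. Put
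\begin{gather*}
\phi_2=a+6-\big(1+999\beta(a+3)\big)\frac{y^2}{\ell_X^2},\qquad
\phi_3=\frac{y-\ell+b}{\ell_X}+\frac32-2(a-2)^2,\\
b=20\int_0^{\max\{y,0\}}(1-\chi^{-2})\,dy',
\end{gather*}
and define
\begin{align*}
W_1&=X^{1+3\delta}(\Phi(x)-\Phi(X))-X^{2-3\delta},&D_1&=\{x>-2,\ a<-2\},\\
W_2&=X^{1.9+6\delta}(e^{\Lambda\phi_2}-1)-X^{2-3\delta},&D_2&=\{x>0,\ \phi_2>-\tfrac12,\ a<\tfrac94\},\\
W_3&=X^{1.9+8\delta}(e^{\Lambda\phi_3}-1)-X^{2-3\delta},&D_3&=\{x>0,\ \phi_3>-\tfrac1{10},\ y<\ell+\tfrac{\ell_X}{250}\}.
\end{align*}
On $D_2$ we have $a>-7$, and $|y|<\ell_X/10$ when $a\ge-1$. So $D_2$ meets the front only along the walls. On $D_3$ we have $1<a<3$ and $y>-2\ell/3$, so $D_3$ lies in the bulk. It joins the upper reservoir to the centre of the strip.

\begin{Lemma}\label{strip}
For $j=1,2,3$, the weight $W_j$ is admissible on $D_j$.
\end{Lemma}
\begin{proof}
\emph{Step 1: convexity on the base.} Let $\xi=|\nabla_BW|$, and for $W_1$ assume $x\ge x_1$. We claim that there is $\omega\to\infty$, with $c\xi/L\le\omega\le C\xi$ and $|\nabla\omega|\le C\omega$, such that
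\begin{equation}\label{convex}
\begin{gathered}
\nabla_B^2W\ge-\omega g_B,\qquad\nabla_B^2W(\nabla_BW,\nabla_BW)\ge4\omega\xi^2,\qquad|\nabla_B^2W|+|\nabla_B^3W|\le C\xi,\\
W_\sigma=o(\xi^2),\qquad\xi|\nabla_BW_\sigma|+|W_{\sigma\sigma}|=o(\omega\xi^2).
\end{gathered}
\end{equation}
For $W_1$ take $\omega=\delta\xi/(4x)$. Then $\xi^2\ge cX^{2+6\delta}$, $\omega\ge cX^{4\delta}$ and $\omega\xi^2\ge cX^{2+12\delta}$. On the other hand $W_\sigma=O(X^{2+5\delta})$, $W_{x\sigma}=O(X^\delta\xi)$ and $W_{\sigma\sigma}=O(X^{2+6\delta})$.

For $W_2$ and $W_3$ it suffices to check that $|\nabla_B\phi_j|\ge c/\ell_X$ and $\nabla_B^2\phi_j\ge-Cg_B/\ell_X^2$. Indeed, the first line of \eqref{convex} then holds for large $\Lambda$, with $\omega$ a multiple of $\ell_X^{-2}(W_j-W_j|_{\phi_j=-\infty})$, so that $\omega\asymp\xi/\ell_X$. The second line holds because $|\partial_\sigma X|=X^{1+\delta}/\delta$ while $\xi\ge cX^{1+6\delta}$.

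Both conditions are clear for $\phi_2$, which has no critical point as a function of $(a,y/\ell_X)$. For $\phi=\phi_3$ we have $\ell_X\phi_y\ge1$ and $\ell_X|\phi_x|\le4+o(1)$. With $k=\partial_y\log\chi\ge0$, its Hessian in the frame $(\chi^{-1}\partial_x,\partial_y)$ has entries
\[
\phi_{11}=k\phi_y+\chi^{-2}(\phi_{xx}-\phi_x\partial_x\log\chi),\qquad\phi_{12}=\frac{\phi_{xy}-k\phi_x}\chi,\qquad\phi_{22}=\frac{40k}{\chi^2\ell_X}.
\]
Since $\partial_xs=o(1)$, each of $\partial_x\log\chi$, $b_{xx}$ and $b_{xy}$ is $o(k)+O(1/\ell_X)$. Up to errors $O(1/\ell_X)$, we get $\ell_X\phi_{11}\ge(1-o(1))k$ and $\ell_X|\phi_{12}|\le5k/\chi$. As $40>25$, the claim follows.

Lemma \ref{crit} with $m=-6\omega$ now settles $W_3$.

\smallskip
\emph{Step 2: the gain at the walls.} Let $W$ be $W_2$, or $W_1$ with $x\ge x_1$. Let $\Pi$ be the projection orthogonal to $E_1$, and put $\mu=\mathbf nW$ and $\gamma=\mu ve^{-\rho}$. Outside the bulk,
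\[
\mu\ge c\,\xi L^{-1/10},\qquad v\asymp L^{4/5}=o(\mu).
\]
For $W_1$ this holds because the strip widens: $\mathbf nx=\ell'+O(L^{-1/5})$. With $(z^1,z^2)=(x,y)$, the differentiation rule gives
\begin{equation}\label{hess}
\nabla^2W=W_{ij}\,dz^idz^j+\tfrac12\gamma\Pi+\Ec,\qquad|\Ec|\le C\xi(L^{-0.49}e^{-\rho}+L^{-1.9}).
\end{equation}
We have omitted an outer $\theta\theta$-component of size $\xi/\lambda$, which is treated in Step 4.

Take $m=-6\omega-\eps\Theta$ in \eqref{comm}, where $\eps$ is a small constant and
\[
\Theta=e^{-\rho}(\xi L^{1/2}u+L^{7/5}),\qquad I=|\nabla f|^2+\xi^2|f|^2,\qquad J=|\Pi\nabla f|^2+(\mu^2u+\mu v)|f|^2 .
\]
Call a term \emph{negligible} if it is at most an arbitrarily small multiple of $|\gamma|J+(\omega+\Theta)I$ when $x_1$ is large and then $\sigma_1$ is small. In the bulk $|\gamma|J$ is a small multiple of $\omega I$.

By \eqref{convex}, the first term of \eqref{hess}, the $\sigma$-derivatives of $W$ and the multiplier $-6\omega$ together contribute at least $\omega I$, up to negligible terms. For $W_1$ this uses $|\nabla x|^2=1+O(L^{-1/5})$. For $W_2$, replacing $\nabla_BW$ by $\nabla W$ costs $C(e^{-\rho}+\lambda^{-2})\xi I/\ell_X$, and $\xi/\ell_X\le L^{1/5}$.

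The second term of \eqref{hess} contributes $2\gamma(|\Pi\nabla f|^2+|\Pi\nabla W|^2|f|^2)$, where $|\Pi\nabla W|=\mu\sqrt u+O(\xi\lambda^{-2})$. For $\rho\ge1$ this controls $\gamma J$. Near the tip, consider the smooth vector field $\mu^2vu(1-\beta(\rho))\mathbf n$. Up to $o(\gamma\mu^2u)$, its divergence is at least $c\gamma\mu v\mathbf 1_{\{\rho\le1\}}$. Pair it with $|f|^2$, integrate by parts, and use
\[
2\mu^2v\sqrt u\,|f||\Pi\nabla f|\le\mu v\big(|\Pi\nabla f|^2+\mu^2u|f|^2\big).
\]
It follows that the second term contributes at least $c\iint\gamma J$, up to negligible terms.

Outside the bulk, $\gamma J\ge c\,\Theta\xi^2|f|^2$. Also $\Theta\le C\xi^2$, $|\nabla\Theta|\le C\xi\Theta$ and $q\le2\xi^2$. So for small $\eps$ the multiplier $-\eps\Theta$ converts part of this gain into $\Theta|\nabla f|^2$. Our total gain is $c\iint|\gamma|J+(\omega+\Theta)I$. It remains to show that all other terms are negligible.

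\smallskip
\emph{Step 3: the remainder $\Ec$.} A wall is fixed by the circle action, so it is a geodesic. Its Euclidean curvature is $O(L^{-1.1})$. Its Riemannian and Euclidean line elements differ by a slow factor $1+O(\lambda^{-2})$. Hence $\nabla^2z^i(E_1,E_1)=O(L^{-1.1})$ on the wall. For $\rho\le1$ the distance to the wall is $O(\sqrt u/v)$, and one derivative of the remainder in $\nabla^2z^i$ costs a factor $v$. Therefore
\[
|\Ec(E_1,E_1)|\le C\xi\big(L^{-1.1}+L^{-0.49}\sqrt u\,e^{-\rho}\big)\le C\xi\big(L^{-1.1}+L^{0.12}ue^{-\rho}\big).
\]
This is a small multiple of $\omega+\Theta$. Every other component of $\Ec$ involves a factor $\Pi$. By Young's inequality it is absorbed by $\gamma\Pi$, at the cost
\[
C\xi L^{-1.9}+CL^{0.1}(\xi L^{-0.49}e^{-\rho})^2/\gamma\le C\xi L^{-1.5}.
\]
The constants in this step do not depend on $\Phi$, so $x_1$ can be fixed before $\Phi$.

\smallskip
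\emph{Step 4: the other terms.} Consider the remaining parts of $\mathcal R$ and \eqref{qdot}. Their leading parts are those for the product of a line and a cigar of curvature $v^2e^{-\rho}$, with $W$ affine and $\T z^i=-ve^{-\rho}\mathbf nz^i$. In that model the curvature, its derivatives, $\nabla\Delta W$ and $\nabla\T W$ have no $E_1$-component. So the leading parts are bounded by
\[
Ce^{-\rho}\Big(v^2|\Pi\nabla f|^2+v^2\mu|f||\Pi\nabla f|+(v^2\mu^2\sqrt u+v^3\mu)|f|^2\Big)\le C(v/\mu)^{1/2}\gamma J .
\]
The corrections to the model contribute at most $C(v^2\eta e^{-\rho}+1)I$. By \eqref{convex} and \eqref{theta}, the terms with higher derivatives of $W$, and the omitted $\theta\theta$-component, contribute at most $C(ve^{-\rho}+1)I$. Finally $v^2\eta+v\le CL^{4/5}$, and $L^{4/5}e^{-\rho}+1=o(\Theta+\omega)$ because $\omega\to\infty$. All these terms are negligible, and we obtain
\begin{equation}\label{gain}
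\iint\omega I\le C\|e^WP^*\psi\|^2 .
\end{equation}

\emph{Step 5: the centre.} On $\{-2\le x\le x_1+1\}$ the geometry is bounded and $|\nabla x|\ge1/2$. Take $\omega=(1+\sup|\nabla^2x|)\,\xi$ and $m=-6\omega$. For large $\Lambda$, \eqref{comm} gives \eqref{gain} for $W_1$ directly. A partition of unity in $x$ joins the two estimates, since it creates errors $O(I)$ and $\omega\to\infty$.
\end{proof}

\subsection{The reservoirs}

Put $Y=V\hs$, $Y_0=5L^{2/3}$, $s_0=10Y_0$, $A=L^{2-3.5\delta}$ and $p=L^{1-2\delta}\hs^{-1/8}$. Our reference weights are
\[
W_0=-L^{2-3\delta}-\hs L^{2-5\delta},\qquad W_*=W_0-L^{1.9+5\delta}.
\]
Define
\begin{align*}
W_4&=-L^{2-3\delta}-\tfrac A4+A\log\tfrac{Y}{2Y_0}-\tfrac\rho2,&D_4&=\{Y>Y_0,\ \varsigma>4,\ \rho<L^2\},\\
W_5&=W_*-L+\min\Big\{\tfrac{(s-s_0)_+^2}{5\hs},\tfrac A4\Big\},&D_5&=\{s>s_0-1,\ \rho>L/2\},\\
W_6&=W_*-L^{1.8}+\tfrac{s^2}{8\hs}+ps,&D_6&=\{20s_0<s<21p\hs\}.
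\end{align*}
On these sets $L>X$, $L^{-10}\le\hs\le1$ and $\chi=L^{100}s$.

\begin{Lemma}\label{front}
The weight $W_4$ is admissible on $D_4$.
\end{Lemma}
\begin{proof}
Use $x$, $\sigma$ and the point $(\rho,\theta)\in\mathsf C$ as coordinates, with the product measure. Localise to $x$-intervals of length $L^{-50}$, and freeze $L$ on each of them. This changes $W_4$ by $O(1)$ and the coefficients of $P^*$ by relative errors $O(L^{-40})$. The cut-offs have gradient $O(L^{-50})$, since $\chi\ge L^{100}$. The two measures differ by a factor between $L^{-C}$ and $L^C$.

The model for $e^{W_4}P^*e^{-W_4}$ is $\partial_\sigma-\Sc_0$, where
\[
\Sc_0=\mathsf D+V^2\mathsf L+A/\hs,\qquad\mathsf D=(L^{100}Y)^{-2}\partial_x^2,
\]
and, on the cigar,
\[
\mathsf L=e^{-\rho/2}(\Delta-\nabla_{\nabla\rho}-R+2\Rm)e^{\rho/2}=\Delta-R/2-u/4+2\Rm .
\]
We have $2\Rm\le R$, and the scalar operator $\Delta+R/2-u/4$ annihilates the positive function $e^{-\rho/2}$. Hence $\mathsf L\le0$. The essential spectrum of $\mathsf L$ lies in $(-\infty,-1/4]$, so $-\mathsf L\le C\mathsf L^2$. The operators $\mathsf D$ and $\mathsf L$ are non-positive and commute. On each slice, therefore,
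\begin{equation}\label{ell}
\|\mathsf Df\|+\|V^2\mathsf Lf\|\le2\big(\|\Sc_0f\|+A\|f/\hs\|\big).
\end{equation}
Since $\partial_\sigma\mathsf D=-2\mathsf D/\hs$,
\[
\partial_\sigma\Sc_0=A/\hs^2-2\Sc_0/\hs+2V^2\mathsf L/\hs .
\]
The form of the last term is at least $-C(VY)^{-1}\|V^2\mathsf Lf\|^2$. As $A=o(VY)$, \eqref{ell} gives
\begin{equation}\label{model}
\|(\partial_\sigma-\Sc_0)f\|^2\ge\|\Sc_0f\|^2+\langle(\partial_\sigma\Sc_0)f,f\rangle\ge\tfrac12\|\Sc_0f\|^2+\tfrac12A\|f/\hs\|^2 .
\end{equation}

On $D_4$ we have $\chi=L^{100}Y(1-\rho/(VY))$ up to negligible errors. By Lemma \ref{formal}, the corrections to $(g_0,\T_0)$ have size $(VY)^{-1}\ge L^{-20}$. So the true operator differs from the model by at most
\[
C(VY)^{-1}\big(V^2|f|+V|\nabla f|+|\nabla^2f|+L^2|\mathsf Df|\big),
\]
and this bound also covers the localisation errors. By \eqref{ell} and elliptic regularity, its norm is at most $o(1)\|\Sc_0f\|+C\|f/\hs\|$. Since $A\to\infty$, it is absorbed by \eqref{model}. The same elliptic estimate controls $\nabla f$ up to a power of $L$.
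\end{proof}

\begin{Lemma}\label{res}
For $j=5,6$, the weight $W_j$ is admissible on $D_j$.
\end{Lemma}
\begin{proof}
Both sets lie in the bulk. Each $x$-derivative comes with a factor $\chi^{-1}\le L^{-100}$ and is negligible.

For $W_5$ we have $q\le-c(1+|\nabla W_5|^2)$, because $4/25<1/5$. The claim follows from
\[
\langle e^WP^*\psi,f\rangle=\iint|\nabla f|^2-(q+o(1))|f|^2,
\]
which is valid for Lipschitz weights.

For $W_6$ put $w=s/(p\hs)\in(0,21)$. The term $W_*$ adds only $-L^{2-5\delta}=o(p^2)$ to $q$. We compute
\[
q=p^2\Big(1+\frac{3w}8-\frac{w^2}{16}+o(1)\Big),\qquad\dot q=\frac{p^2}{\hs}\Big(\frac12-\frac{31w}{64}+\frac{w^2}{16}+o(1)\Big).
\]
With $m=1/(2\hs)$ this gives
\[
\dot q+mq=\frac{p^2}\hs\Big(1-\frac{19w}{64}+\frac{w^2}{32}+o(1)\Big)\ge\frac{p^2}{4\hs}.
\]
The eigenvalues of $\nabla_B^2W_6$ are $\partial_s^2W_6=1/(4\hs)$ and $s^{-1}\partial_sW_6\ge1/(4\hs)$. Also $\nabla\Delta W_6=o(p)$. Lemma \ref{crit} applies with $\xi=7p$ and $\omega=1/(200\hs)$.
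\end{proof}

\subsection{Proof of Proposition \ref{key}$(ii)$}

Set $\Wc=\min\{W_1(|x|,\sigma),-L^{2-3\delta}\}$. It has the stated size and Lipschitz bounds. We have $W_j\le0.95\Wc$ on $D_j$ for $1\le j\le6$, and $W_0\le0.95\Wc$ on $\{a\ge-10\}$. For $|a|\le10$,
\begin{equation}\label{compare}
W_0=-X^{2-3\delta}+O(X^{1.9}),\qquad W_1(|x|,\sigma)=W_0+O(X^{1.9+4\delta}).
\end{equation}
Let $\Sigma=\{-4\le a\le-2\}$, and put
\[
\mathcal M=\|\psi\|_{W_0,\Sigma},\qquad\mathcal N=\mathcal M+\|e^{0.9\Wc}P^*\psi\|_{L^2}.
\]
We shall show that $\mathcal M=o(1)\mathcal N$. Each estimate is applied to $\zeta\psi$, where $\zeta$ is a cut-off whose derivatives are bounded by powers of $L$. Such powers are absorbed whenever two weights differ by at least $L$.

\smallskip
\emph{Step 1: the closed strip.} Use $W_1$, cutting off in $-3\le a\le-2$ and in $-2\le x\le-1$. On the first set $W_1\le W_0-L$. On the second, $W_1(x,\sigma)\le W_1(|x|,\sigma)-cX$. Add the reflected estimate and absorb the central errors. This gives
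\begin{equation}\label{one}
\|\psi\|_{\Wc,\{a\le-3\}}\le C\mathcal N .
\end{equation}

\emph{Step 2: a rough bound elsewhere.} Let $\psi'=\beta(a+5)\psi$. By Kato's inequality, $(\T+R-\Delta-\mathcal V)|\psi'|\le|P^*\psi'|$. The function $\Psi=W_0-L$ satisfies the hypothesis of Lemma \ref{barrier} on $\{a\ge-4\}$, since $-\Psi_\sigma=L^{2-5\delta}$ and $\Psi_x=O(L^{1-3\delta})$. Pairing with $Ue^\Psi$ gives
\[
\iint Ue^\Psi|\psi'|\le\iint Ue^\Psi|P^*\psi'|\le C\mathcal N,
\]
where we used that volumes grow polynomially in $L$. Interior estimates on cylinders of radius $L^{-20}$ turn this into an $L^2$ bound for $\psi'$ and $\nabla\psi'$, with the loss of a power of $L$. Together with \eqref{compare} and \eqref{one}, this yields
\begin{equation}\label{two}
\|\psi\|_{W_*,\{a\ge-10\}}\le C\mathcal N .
\end{equation}

\emph{Step 3: the fast front.} Use $W_4$, cutting off in $Y_0\le Y\le2Y_0$ and in $L^2/2\le\rho\le L^2$. On both sets $W_4\le W_*-L$, so \eqref{two} controls the errors. Hence
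\begin{equation}\label{three}
\|\psi\|_{W_*+A/2,\ D_4\cap\{Y\ge6Y_0,\ \rho\le L\}}\le C\mathcal N .
\end{equation}

\emph{Step 4: Gaussian decay.} Use $W_5$. Cut off in $s_0-1\le s\le s_0$, where \eqref{two} applies, and in $L/2\le\rho\le L$, where \eqref{three} applies. Then
\begin{equation}\label{four}
\|\psi\|_{W_5,\{s\ge s_0,\ \rho\ge L\}}\le C\mathcal N .
\end{equation}

\emph{Step 5: the mouth of the reservoir.} Use $W_6$, cutting off in $20p\hs\le s\le21p\hs$ and in $20s_0\le s\le20s_0+1$. On the first set
\[
\frac{s^2}{8\hs}+ps\le0.175\,\frac{s^2}\hs\le\frac{(s-s_0)^2}{5\hs}\le89L^{2-4\delta}\le\frac A4,
\]
so \eqref{four} applies. On $D_6$ we have $\hs^{7/8}\ge L^{-1/3}$, and thus $p\le L^{1.05}$. On the second set it follows that $s^2/(8\hs)+ps\le4ps=o(L^{1.8})$, so \eqref{two} applies.

Now let $O_1=\{1\le a\le3,\ \ell_X/500\le s\le\ell_X/250\}$. There $p\ge L^{1+10\delta}$ and $s=o(p\hs)$, so the cut-off equals $1$. We obtain
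\begin{equation}\label{five}
\|\psi\|_{W_0+X^{1.9+9\delta},\,O_1}\le C\mathcal N .
\end{equation}

\emph{Step 6: back to $\Sigma$.} Use $W_3$. Cut off in $O_1$, where \eqref{five} applies, and in $-1/10\le\phi_3\le-1/20$, where \eqref{two} applies by \eqref{compare}. We have $\phi_3\ge1/10$ on $O_2=\{x>0,\ |a-2|\le1/4,\ |y|\le\ell_X/4\}$. Hence
\[
\|\psi\|_{W_0+X^{1.9+7\delta},\,O_2}\le C\mathcal N .
\]
Finally use $W_2$. Cut off in $2\le a\le9/4$, which within $D_2$ lies in $O_2$, and in $-1/2\le\phi_2\le-1/4$, where \eqref{two} applies. On $\Sigma$ we have $\phi_2\ge1/2$. The same argument works for $x<0$, so
\[
\|\psi\|_{W_0+X,\,\Sigma}\le C\mathcal N .
\]

Thus $\mathcal M\le C\exp(-\sigma_1^{-1/\delta})\,\mathcal N$. Since $\mathcal M$ is finite, for small $\sigma_1$ we conclude that $\mathcal N\le2\|e^{0.9\Wc}P^*\psi\|_{L^2}$. As $1.1\Wc\le W_*$ on $\{a\ge-3\}$, the bounds \eqref{one} and \eqref{two} give \eqref{obs}. This completes the proof of Proposition \ref{key}, and with it that of Theorem \ref{main}. \qed

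\end{document}
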